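# Analytic Kondratiev regularity and exponential hp-approximation on arbitrary subanalytic domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove weighted analytic regularity for semilinear elliptic systems on every bounded subanalytic open set $\Omega\subset\mathbb R^d$. Curved edges, cracks, cusps and tangential contacts are allowed, and the data need not be small. For Dirichlet problems with analytic data we obtain the $hp$-approximation rate $\exp(-bN^{1/(2d-1)})$, previously known for polygons and for linear problems on three-dimensional polyhedra. The results also hold for the stationary Navier–Stokes equations when $\Omega$ is Lipschitz. The main new tool is a trivialization of subanalytic families that is both bi-Lipschitz in space and holomorphic in the parameters, with uniform bounds.

## 1. Introduction

Dahlke, Hansen, Schneider and Sickel [10] study Kondratiev spaces in order to describe solutions of equations such as $-\Delta u+u^n=f$ on singular domains, and to learn how fast these solutions can be approximated. The strongest answer of this kind is weighted *analytic* regularity, which gives exponential rates. The best results known to me are the following.

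* **Finite order.** Kondratiev regularity is known for linear problems on polyhedral domains [4, 18], and for semilinear problems under a smallness condition [11]. It gives algebraic rates.
* **Analytic, linear.** Babuška and Guo [3] treated curvilinear polygons and obtained the rate $\exp(-bN^{1/3})$. Costabel, Dauge and Nicaise [9] treated constant-coefficient systems on three-dimensional polyhedra with flat faces. This led to the rate $\exp(-bN^{1/5})$ [23].
* **Analytic, nonlinear.** The Navier–Stokes equations [17] and semilinear equations [14] have been treated on polygons.
* **Subanalytic domains.** Valette [26] proved weak solvability, and $W^{1,p}$ estimates under conditions on the tangent cones.

I know of no weighted analytic regularity theorem for nonlinear problems on three-dimensional polyhedra, for general curved polyhedra, or for general cusps. We treat these together, in every dimension.

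### The problems

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be bounded, open and subanalytic. For example, $\Omega$ may be any bounded open set defined by a Boolean combination of polynomial inequalities. We consider real weak solutions of three problems.

**(E) Semilinear systems.** Let $\Gamma\subset\partial\Omega$ be closed and subanalytic. Let $V$ be the closure in $H^1(\Omega)$ of the vector-valued functions vanishing near $\Gamma$. The solution $u\in V$ satisfies
$$\int_\Omega (A\nabla u-F):\nabla\varphi+(B\nabla u+P(x,u))\cdot\varphi=0\qquad(\varphi\in V).$$
Here $P$ is a polynomial in $u$ of degree at most $n$, where $n\ge1$. We assume Gårding's inequality $\int A\nabla\varphi:\nabla\varphi\ge c\|\nabla\varphi\|_2^2-C\|\varphi\|_2^2$ on $V$, and that $V\subset L^{n+1}$ is compact. For Dirichlet conditions ($\Gamma=\partial\Omega$), compactness means $(d-2)(n+1)<2d$.

**(S) Scalar equations of any degree.** The function $u\in H^1_0\cap L^\infty$ solves $-\operatorname{div}(A\nabla u)+P(x,u)=0$. Here $A$ is uniformly positive definite and $n\geq 1$ is arbitrary.

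**(NS) Navier–Stokes.** Here $d\le3$ and $\Omega$ is connected and Lipschitz. The pair $(u,\pi)\in H^1_0\times L^2$ solves
$$-\nu\Delta u+(u\cdot\nabla)u+\nabla\pi=f,\qquad \operatorname{div}u=0,\qquad \textstyle\int\pi=0,\qquad \nu>0 .$$

In (S) and (NS) put $\Gamma=\partial\Omega$. The *data* are the entries of $A,B,F,f$ and the coefficients of $P$. We distinguish two cases.

* **Analytic Dirichlet case:** $\Gamma=\partial\Omega$ and the data are analytic near $\overline\Omega$. Put $d_*=d-1$.
* **General case:** the data are bounded functions with subanalytic graphs. This includes transmission problems. Put $d_*=d$.

Solutions need not be small, unique or nondegenerate. Throughout, $v$ denotes any component of $u$, $\nabla u$ or $\pi$.

### The results

A *cell* is a bounded subanalytic set which, in some orthonormal coordinates, has the form
$$K=\{x:\ a_i(x_1,\dots,x_{i-1})<x_i<b_i(x_1,\dots,x_{i-1}),\ 1\le i\le d\},$$
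with $a_i<b_i$ analytic on the corresponding projection of $K$. The equations $x_i=a_i+s_i(b_i-a_i)$ define a diffeomorphism $\psi:(0,1)^d\to K$. Put $w_i=s_i(1-s_i)$, $W_j=w_1\cdots w_j$, and
$$\mathcal D^\alpha v=\big[w_1^{\alpha_1}\cdots w_{d_*}^{\alpha_{d_*}}\,\partial_s^\alpha(v\circ\psi)\big]\circ\psi^{-1}.$$

**Theorem 1 (regularity).** *Up to a null set, $\Omega$ is a finite disjoint union of cells $K$ on which every solution is analytic and satisfies*
$$\|\mathcal D^\alpha v\|_{L^q(K)}\le C^{|\alpha|+1}\alpha!\qquad(\alpha\in\mathbb N_0^d).\tag{1}$$
*If $\Gamma=\partial\Omega$, this holds for some $q>2$. Otherwise it holds for every $1\le q<2$. The cells depend only on $\Omega$, $\Gamma$ and the data. In the analytic Dirichlet case they depend only on $\Omega$.*

For $q>2$, Hölder's inequality turns (1) into the familiar Kondratiev form: an $L^2$ estimate with the additional weight $W_{d_*}^{-\sigma}$, for some $\sigma>0$.

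Partition $(0,1)$ into the intervals $[2^{-l},2^{1-l}]$, $l\ge2$, and their mirror images. Using this partition in the first $d_*$ variables divides $(0,1)^d$ into *boxes* $T$. Let $S_L$ consist of the functions that are polynomials of degree at most $L$ in each $s_i$ on every element $\psi(T)$ whose box has all sides at least $2^{-L}$, and that vanish elsewhere. Then $N=\dim S_L\asymp L^{d+d_*}$.

**Theorem 2 (exponential approximation).** *With $q$ as in Theorem 1, there are $b,C>0$ such that the following hold.*

*(a) There is $u_L$ with components in $S_L$ such that, with gradients taken elementwise,*
$$\|u-u_L\|_{L^q(\Omega)}+\|\nabla u-\nabla u_L\|_{L^q(\Omega)}\le C\exp\big(-bN^{1/(d+d_*)}\big).$$
*The pressure is approximated in $L^q$ at the same rate.*

*(b) If $\Gamma=\partial\Omega$, the same rate holds in the $H^1$ norm for spaces $V_L\subset H^1_0(\Omega)$ of dimension at most $N$, obtained from $S_L$ by a mollification and a cutoff.*

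In the analytic Dirichlet case the exponent is $1/(2d-1)$. So the classical exponents $1/3$ and $1/5$ hold on every subanalytic domain. For coercive linear problems, Céa's lemma gives the same rate for the Galerkin solution in $V_L$.

The constants depend on the solution. I do not bound the number of cells, and I do not claim that the meshes of neighbouring cells match.

### Method

We move a point of $\Omega$ by bi-Lipschitz maps that preserve $\Omega$ and depend holomorphically on the displacement (§3). The implicit function theorem then shows that the solution is holomorphic along the motion (§4). Sections 5 and 6 remove the last weight and prove higher integrability.

The use of the implicit function theorem follows the parameter trick [2] and shape holomorphy [8]. Bi-Lipschitz trivializations go back to Mostowski, Parusiński [21] and Valette [25]. Trivializations analytic in the parameter are due to Parusiński and Păunescu [22]. We need both properties at once, with bounds that stay uniform as the geometry degenerates.

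## 2. Tools

"Definable" means globally subanalytic. Bounded subanalytic sets are definable. Definable functions are extended by zero when convenient. The positive constants $C,c,b,M,\sigma$ may change from line to line.

**(T1) Basic facts [12].** Definable sets and functions admit analytic cell decompositions. Closures, derivatives, limits and infima of definable objects are definable. A positive definable function of $t>0$ is at least $t^M$ for small $t$. Hence a continuous definable function on $(0,1)^j$ is $O(W_j^{-M})$.

**(T2) Preparation [16, 21].** Given finitely many definable functions of $(y,t)\in\mathbb R^k\times\mathbb R$, there is a finite definable partition with the following property. On each piece there is a definable $\theta(y)\ne t$ such that each function has the form
$$c_0(y)|t-\theta(y)|^{r_0}\,U\big(c_1(y)|t-\theta(y)|^{r_1},\dots,c_j(y)|t-\theta(y)|^{r_j}\big).$$
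The $c_i$ are definable and the $r_i$ are rational. The argument of $U$ has bounded range, and $U$ is analytic and nonzero near the closure of this range.

**(T3) Lipschitz graphs [15].** A definable set of dimension at most $j$ in $\mathbb R^d$ lies in finitely many graphs of definable Lipschitz maps $\mathbb R^j\to\mathbb R^{d-j}$, each in suitable orthonormal coordinates.

**(T4) Valette's regular vector theorem [25].** Let $(A_p)_{p\in\mathbb R^k}$ be a definable family of subsets of $\mathbb R^m$ with empty interior. There is a definable family of uniformly bi-Lipschitz homeomorphisms $\Theta_p$ of $\mathbb R^m$ such that $\Theta_p(A_p)$ lies in the graphs of finitely many definable, uniformly Lipschitz functions $\eta_1(p,\cdot)\le\dots\le\eta_J(p,\cdot)$ on $\mathbb R^{m-1}$.

**(T5) Local analyticity [1], [20, Ch. 6].** Consider one of our equations, with analytic data, on the unit ball. Alternatively, consider it on the part of the ball on one side of an analytic graph through the centre, with $u=0$ on the graph. Then $|\partial^\beta v|\le C^{|\beta|+1}\beta!$ within distance $1/2$ of the centre. The constant depends only on the ellipticity, on analytic bounds for the data and the graph, and on a bound for $\|u\|_{H^1}$ in (E), $\|u\|_\infty$ in (S), or $\|u\|_{H^1}+\|\pi\|_2$ in (NS). This combines the usual subcritical bootstrap with the classical analyticity estimates.

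## 3. Holomorphic Lipschitz motions

We work with families, over arbitrary index sets, of functions of a small variable $z\in\mathbb R^l$. **All radii and constants are uniform over the family.**

For a family of functions $f$ and numbers $M_f\ge0$, write $f\lhd M_f$ if there are $r,C>0$ such that each $f$ extends holomorphically from the real ball $|z|<r$ to the complex ball, with $|f|\le CM_f$. Call the family *tame* if $f\lhd|f(0)|$. By the Schwarz lemma, a tame family satisfies
$$|f(z)-f(0)|\le C|z|\,|f(0)|.$$
Hence tameness is preserved by products, by sums of nonnegative functions, and by powers $|f|^r$ of nonvanishing functions. It is also preserved by applying a unit $U$ as in (T2) to bounded tame arguments. In particular, an expression as in (T2) is tame whenever its ingredients $c_i(y)$ and $t-\theta(y)$ are tame.

The first lemma is close to known analytic parametrization theorems [5, 7]. For a cell and $s\in(0,1)^d$, put
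$$p_s(z)=\psi(s_1+w_1z_1,\dots,s_d+w_dz_d).$$

**Lemma 3.** *Let $E\subset\mathbb R^d$ be bounded and definable, and let $\mathcal H$ be a finite set of definable functions. Up to a null set, $E$ is a finite disjoint union of cells, in any prescribed orthonormal coordinates, such that the families $(h\circ p_s)_s$ are tame for all $h\in\mathcal H$ and for $h=b_i-a_i$.*

*Proof.* Use induction on $d$, starting from the trivial case $d=0$. Prepare $\mathcal H$ in the variable $x_d$. Take an analytic cell decomposition compatible with $E$, with the pieces, and with the signs of $x_d-\theta$. On an open cell in $E$, either $\theta\le a_d$ or $\theta\ge b_d$. Accordingly,
$$|x_d-\theta|=(a_d-\theta)+s_d(b_d-a_d)\quad\text{or}\quad |x_d-\theta|=(\theta-b_d)+(1-s_d)(b_d-a_d).$$
Apply the induction hypothesis to the base of the cell and to the functions $c_i$, $a_d-\theta$, $\theta-b_d$ and $b_d-a_d$. The families $s_d+w_dz_d$ and $1-s_d-w_dz_d$ are tame. So $|x_d-\theta|$ is a sum of nonnegative tame functions, and the lemma follows. ∎

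Now let $p(z)\in\mathbb R^k$ be any family of maps. A *motion of $\mathbb R^m$* over this family assigns to each member maps $\Phi_z:\mathbb R^m\to\mathbb C^m$, for complex $|z|<r$, such that

* $\Phi_z(x)$ is holomorphic in $z$, and real for real $z$;
* $\Phi_0=\mathrm{id}$ and $\operatorname{Lip}\Phi_z\le C$.

The Schwarz lemma gives $\operatorname{Lip}(\Phi_z-\mathrm{id})\le C|z|$. So $\Phi_z$ is a bi-Lipschitz homeomorphism of $\mathbb R^m$ for small real $z$. By Cauchy's estimates, the Taylor series of $\Phi_z$ in $z$ converges in the Lipschitz seminorm. Thus $D\Phi_z(x)\lhd1$ for almost every $x$, and the same holds for the derivative along any fixed line.

The motion *tames* a function $g(p,x)$ if the family $z\mapsto g(p(z),\Phi_z(x))$, indexed also by $x$, is tame. It *preserves* a set $X\subset\mathbb R^k\times\mathbb R^m$ if it tames the indicator function of $X$. In terms of fibres, this says that $\Phi_z(X_{p(0)})=X_{p(z)}$ for small real $z$.

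**Lemma 4.** *For every definable $g$ on $\mathbb R^k\times\mathbb R^m$ there are finitely many definable sets $X_j\subset\mathbb R^k\times\mathbb R^m$ and definable functions $h_j$ on $\mathbb R^k$ with the following property. If all $h_j\circ p$ are tame, then every motion preserving all $X_j$ tames $g$.*

*Proof.* We use induction on $m$. For $m=0$ take $h_1=g$.

Say that $g$ is *good on* a definable set $E$ if the conclusion holds for trajectories starting in $E$. We may always require $E$ to be preserved, so this depends only on $g|_E$. It suffices to prove goodness on each piece of a finite definable partition.

*Step 1: functions independent of some $x_i$ are good.* Write $x=(\hat x,x_i)$. For each fixed $x_i$, deleting the $i$-th component of $\Phi_z(\hat x,x_i)$ gives a motion of $\mathbb R^{m-1}$. This motion preserves $X'$ if $\Phi$ preserves the cylinder over $X'$. Now apply the induction hypothesis, with $x_i$ as an additional index.

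It follows that every $g$ is good on a definable set whose fibres have empty interior. Indeed, on each cell of such a set some $x_i$ is a definable function of the other variables.

*Step 2: reduction.* By (T2) and Step 1, it remains to treat
$$G=x_m-\theta(p,x_1,\dots,x_{m-1}).$$
Its derivatives $\partial_jG$ in $x$ are independent of $x_m$, so they are good. We may discard the set where $G=0$. We may also discard the set where $G(p,\cdot)$ is not locally $C^1$, since its fibres have empty interior.

Partition the rest according to the sign of $G$, the index $i$ of the largest $|\partial_iG|$, and the sign of $\partial_iG$. Decompose into cells with $x_i$ as the last variable. Cells that are graphs are covered by Step 1. After changes of sign, a remaining cell has the form
$$E=\{(p,\hat x)\in E',\ a(p,\hat x)<x_i<a'(p,\hat x)\},$$
and on it
$$G>0,\qquad \partial_iG=\max_j|\partial_jG|\ge1 .$$
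These inequalities force $a$ to be finite. The limit $G^*(p,\hat x)=\lim_{x_i\downarrow a}G\ge0$ exists, and it is good by Step 1. Subdivide $E'$ so that $G^*$ is continuous.

For $a<x_i<t<a'$ we have $G^*(p,\hat x)\le G(p,\hat x,x_i)\le G(p,\hat x,t)$. Hence, for fixed $p$, the function $G|_E$ extends continuously to the graph of $a$, with value $G^*$.

*Step 3: integration.* Require that both $E$ and the graph of $a$ be preserved. For $x\in E_{p(0)}$ put $x(t)=(\hat x,t)$ and $t_0=a(p(0),\hat x)$. Regard $G^*$ as a function of $(p,x)$. For small real $z$,
$$G(p(z),\Phi_zx)=G^*\big(p(z),\Phi_zx(t_0)\big)+\int_{t_0}^{x_i}\nabla_xG\big(p(z),\Phi_zx(t)\big)\cdot\partial_t\Phi_zx(t)\,dt .$$
The first term is $\lhd G^*(p(0),\hat x)$. The integrand is $\lhd\partial_iG(p(0),x(t))$, uniformly in $t$. Its holomorphic extension is measurable in $t$, because its Taylor coefficients are limits of real difference quotients. The whole expression is therefore
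$$\lhd\ G^*(p(0),\hat x)+\int_{t_0}^{x_i}\partial_iG(p(0),x(t))\,dt=G(p(0),x).\qquad∎$$

**Theorem 5 (holomorphic Lipschitz isotopy).** *For every finite set $\mathcal G$ of definable functions on $\mathbb R^k\times\mathbb R^m$ there is a finite set $\mathcal H$ of definable functions on $\mathbb R^k$ with the following property. Over every family $p$ such that $h\circ p$ is tame for all $h\in\mathcal H$, there is a motion taming $\mathcal G$.*

*Proof.* We use induction on $m$; the case $m=0$ is trivial. By Lemma 4 it suffices to preserve finitely many definable sets $X$.

Apply (T4) to the union of the boundaries of their fibres. To the resulting *original* functions $\eta_i$, add $\eta_1-1$, $\eta_J+1$ and the averages $(\eta_i+\eta_{i+1})/2$. For every function in the enlarged list put
$$R_i(p,y)=\Theta_p^{-1}\big(y,\eta_i(p,y)\big).$$
By induction, for a suitable $\mathcal H$, there is a motion $\phi$ of $\mathbb R^{m-1}$ that

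* tames all components of $R_i$, $R_i-R_j$ and $D_yR_i$;
* preserves the sets where $R_i(p,\cdot)$ is locally $C^1$, and the sets $\{R_i(p,y)\in X_p\}$.

Let $R_i^z(y)$ be the holomorphic extension of $R_i(p(z),\phi_zy)$. For a dense set of pairs $y,y'$, the segment $[y,y']$ meets the non-$C^1$ locus of $R_i^0$ in finitely many points. Integrating the chain rule along it gives
$$R_i^z(y)-R_i^z(y')\lhd|y-y'|.$$
By Montel's theorem and continuity in $y$ for real $z$, this holds for all pairs.

Since $\Theta_p$ is uniformly Lipschitz, $|y-y'|\le C|R_i^0(y)-R_j^0(y')|$. Therefore, for small complex $z$,
$$|R_i^z(y)-R_j^z(y')|\le C|R_i^0(y)-R_j^0(y)|+C|y-y'|\le C|R_i^0(y)-R_j^0(y')| .$$
So $\Phi_z(R_i^0(y)):=R_i^z(y)$ is well defined and uniformly Lipschitz on the closed set $\bigcup_iR_i^0(\mathbb R^{m-1})$.

Extend $\Phi_z-\mathrm{id}$ to $\mathbb R^m$ by Whitney's operator [24, Ch. VI]. This operator increases Lipschitz seminorms by at most a dimensional factor. Each extended value is a fixed finite real linear combination of given values. The result is therefore a motion.

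It remains to check that $X$ is preserved. At the points $R_i^0(y)$, membership in $X$ is preserved by the choice of $\phi$. Let $H_p$ be the union of the hypersurfaces $R_i(p,\mathbb R^{m-1})$ for the original indices. For real $z$, the homeomorphism $\Phi_z$ maps $H_{p(0)}$ onto $H_{p(z)}$. So it maps complementary components onto complementary components. Each component of $\mathbb R^m\setminus H_p$ lies inside or outside $X_p$, and each meets one of the added hypersurfaces. Hence $X$ is preserved everywhere. ∎

## 4. Solutions along motions

**Proposition 6.** *Let $\Phi$ be a motion of $\mathbb R^d$ that preserves $\Omega$, $\Gamma$ and some fixed point. In the general case, assume also that it tames the data. Then $z\mapsto u\circ\Phi_z\in H^1(\Omega)$ and $z\mapsto\pi\circ\Phi_z\in L^2(\Omega)$ extend holomorphically, with radius and bound uniform over the family.*

*Proof.* *Step 1: making the linearization invertible.* Let $\mathcal L$ be the linearization at $u$. In (NS), take its velocity part. Then
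$$\langle\mathcal L\varphi,\varphi\rangle\ge c\|\varphi\|_{H^1}^2-\lambda\|\varphi\|_2^2$$
for some $\lambda>0$. This follows from Ehrling's lemma and the compact embedding into $L^{n+1}$ in (E), or into $L^4$ in (NS). In (S) it follows from $u\in L^\infty$.

Let $\Pi$ be the $L^2(\Omega)$-projection onto the polynomials of a large fixed degree, and let $e_j$ be an orthonormal basis of its range. By compactness, $I-\Pi$ has arbitrarily small norm from the energy space to $L^2$ once the degree is large. So $\mathcal L+\lambda\Pi$ is coercive. To the weak equation for an unknown $\tilde u$, add the term
$$\lambda\sum_j\Big(\int\tilde u\cdot e_j-u_j\Big)\int e_j\cdot\varphi,\qquad u_j:=\int u\cdot e_j .$$
The given solution also solves this modified equation.

In (NS), write the two constraints as $\int g\operatorname{div}\tilde u+\int\tilde\pi\int g=0$ for all $g\in L^2$. The modified linearization is then an isomorphism $\mathcal X\to\mathcal X^*$, where $\mathcal X=V$ in (E) and $\mathcal X=H^1_0\times L^2$ in (NS). This follows from the Lax–Milgram lemma and the inf-sup condition on Lipschitz domains.

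*Step 2: problems (E) and (NS).* Let $U=u$ or $U=(u,\pi)$. For real $z$, composition with $\Phi_z$ is an automorphism of $\mathcal X$. Changing variables in every integral gives
$$\mathcal F(\mathbf c_z,U\circ\Phi_z)=0 .$$
Here $\mathcal F$ is a fixed continuous polynomial map, and $\mathbf c_z$ is a finite list of $L^\infty$ coefficients. Each coefficient is a polynomial in $\det D\Phi_z$, the entries of $(D\Phi_z)^{-1}$, and the data and the $e_j$ composed with $\Phi_z$.

Since a point is fixed, $|\Phi_z(x)-x|\le C|z|$ on $\Omega$. So $g\circ\Phi_z\lhd1$ for every $g$ analytic near $\overline\Omega$. The same holds for tamed bounded data. Hence $\mathbf c_z$ is holomorphic in $L^\infty$, and $\|\mathbf c_z-\mathbf c_0\|_\infty\le C|z|$.

Complexify. The implicit function theorem gives a locally unique, bounded, holomorphic solution $\mathcal U(\mathbf c)$ near $(\mathbf c_0,U)$. This map does not depend on the motion. For real $z$, the map $z\mapsto U\circ\Phi_z$ is continuous in $\mathcal X$, by the chain rule and the density of continuous functions in Lebesgue spaces. Local uniqueness and connectedness give $U\circ\Phi_z=\mathcal U(\mathbf c_z)$ on a uniform real ball. The right-hand side is the required extension.

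*Step 3: problem (S).* Put $\mathcal X=H^1_0\cap L^{nd}$. For complex $\tilde A$ close to $A$ in $L^\infty$, let $G_{\tilde A}$ be the Dirichlet solution operator of $-\operatorname{div}\tilde A\nabla$. We claim that $G_{\tilde A}:L^d\to L^{\kappa nd}$ is uniformly bounded, where $\kappa=d/(d-1)$. The argument is the standard $L^p$-dissipativity computation; compare [6].

Let $\varphi=G_{\tilde A}g$ and $j=nd$. For $R>0$ put $t=\min(|\varphi|,R)$ and $y=|\varphi|t^{(j-2)/2}$. Test the equation with $\bar\varphi\,t^{j-2}$. For the real matrix $A$, the real part of the form is at least $c\int t^{j-2}|\nabla\varphi|^2$. The perturbation contributes at most $(j-1)\|\tilde A-A\|_\infty$ times the same integral. By Sobolev's and Hölder's inequalities,
$$\|y\|_{2\kappa}^2\le C\int|g|\,y^{2(j-1)/j}\le C\|g\|_d\,\|y\|_{2\kappa}^{2(j-1)/j}.$$
Letting $R\to\infty$ proves the claim.

Thus $G_{\tilde A}:L^d\to\mathcal X$ is locally bounded in $\tilde A$. It is holomorphic as a map into $H^1_0$, and hence also as a map into $\mathcal X$. It is compact, by the compactness of $L^d\subset H^{-1}$ and interpolation.

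Write the transformed equation as $\tilde u+G_{\tilde A}\mathcal N(\mathbf c,\tilde u)=0$, where $\mathcal N$ is a continuous polynomial map into $L^d$. Its linearization is the identity plus a compact operator, and it is injective by Step 1. The argument of Step 2 now applies. ∎

**Proposition 7.** *There is a closed, nowhere dense, definable set $Z\supset\partial\Omega$ such that $v$ is analytic on $\Omega\setminus Z$ and, with $\delta=\operatorname{dist}(\cdot,Z)$,*
$$|\nabla v|\le C\delta^{-d/2-1}.\tag2$$
*Every definable $E\subset\Omega$ is, up to a null set, a finite disjoint union of cells in any prescribed orthonormal coordinates, on which the families $(b_i-a_i)\circ p_s$ are tame and*
$$v\circ p_s\lhd W_d(s)^{-M}.\tag3$$
*The cells do not depend on the solution. In the analytic Dirichlet case they do not depend on the data.*

*Proof.* By Lemma 4 with $k=0$, there are definable sets $X_j\subset\mathbb R^d$, including $\Omega$, whose preservation implies the hypotheses of Proposition 6. In the analytic Dirichlet case, $\Omega$ and one point suffice. Put $Z=\bigcup_j\partial X_j$.

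Apply Theorem 5, with $k=m=d$, to the indicator functions of the sets $\mathbb R^d\times X_j$ and of the diagonal $\{x=p\}$. Apply Lemma 3 to $E\setminus Z$ and the resulting set $\mathcal H$. On each cell we obtain a motion over $(p_s)$ that preserves all $X_j$ and satisfies
$$\Phi_z(x_0)=p_s(z),\qquad x_0:=\psi(s).$$

Let $\delta_0=\delta(x_0)$. Choose a smooth $\chi$ supported in $B(0,1/2)$ and equal to $1$ on $B(0,1/4)$. For $\zeta\in\mathbb C^d$ put
$$\Psi_{z,\zeta}(x)=\Phi_z(x)+\chi\Big(\frac{x-x_0}{\delta_0}\Big)\big[x-x_0+\delta_0\zeta+\Phi_z(x_0)-\Phi_z(x)\big].$$
On the ball $B_0=B(x_0,\delta_0/2)$, the bracket is $O(\delta_0)$ and uniformly Lipschitz. So $\Psi$ is a motion with parameter $(z,\zeta)$.

For real parameters, the homeomorphisms $\Psi_{z,\zeta}$ and $\Phi_z$ agree outside $B_0$. They therefore map $B_0$ onto the same set. Since $B_0$ lies inside or outside each $X_j$, the motion $\Psi$ preserves all $X_j$.

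On $B(x_0,\delta_0/4)$, the map $\Psi_{z,\zeta}$ is a translation. By Proposition 6,
$$v^{z,\zeta}(y)=v\big(p_s(z)+\delta_0(\zeta+y)\big)$$
extends holomorphically in $(z,\zeta)$, with values in $L^2(B(0,1/4))$ and bound $C\delta_0^{-d/2}$.

The distributional identity $\partial_\zeta v^{z,\zeta}=\partial_yv^{z,\zeta}$ holds for real parameters, and hence for complex ones. Cauchy's estimates in $\zeta$ therefore bound all $y$-derivatives. By Sobolev embedding we may evaluate at $y=0$, and we obtain $v\circ p_s\lhd\delta_0^{-d/2}$. Since $1/(\delta\circ\psi)$ is continuous and definable, (T1) gives (3).

The same argument with $\Phi_z=\mathrm{id}$ applies at every $x_0\in\Omega\setminus Z$. It gives analyticity there, and (2). ∎

## 5. Removing the last weight

For $x\in\Omega$, let $\ell_i(x)$ be the length of the maximal segment in $\Omega$ through $x$ parallel to the $i$-th coordinate axis.

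**Lemma 8.** *In the analytic Dirichlet case there is a finite union $Y$ of definable Lipschitz graphs of dimension $d-2$, depending only on $\Omega$, such that on $\Omega\setminus Y$*
$$|\partial^\beta v|\le C^{|\beta|+1}\beta!\,\rho^{-|\beta|-M},\qquad \rho:=\min\{\operatorname{dist}(\cdot,Y),\ell_1,\dots,\ell_d\}.$$

*Proof.* *Step 1: boundary sheets.* By (T3), cover $\partial\Omega$ by the graphs of definable Lipschitz functions $\xi_j$ on $\mathbb R^{d-1}$. Apply Lemma 4 to $\nabla\xi_j$, and let $Z_j$ be a closed, nowhere dense, definable set containing the boundaries of the resulting sets and the non-$C^1$ locus of $\xi_j$. The motions $y\mapsto y+\delta_0\chi((y-y_0)/\delta_0)\zeta$, with $\delta_0=\operatorname{dist}(y_0,Z_j)$, preserve these sets. Hence
$$|\partial^\beta\nabla\xi_j|\le C^{|\beta|+1}\beta!\,\operatorname{dist}(\cdot,Z_j)^{-|\beta|}.$$

Enlarge $Z_j$ to contain the boundary of $\{y:(y,\xi_j(y))\in\partial\Omega\}$. By (T1) and (T3), choose $Y$ to contain the graphs of $\xi_j|_{Z_j}$ and all points where $\partial\Omega$ is not an embedded analytic hypersurface.

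Now let $y\in\partial\Omega\setminus Y$ and $r\le c\operatorname{dist}(y,Y)$. The component of $\partial\Omega\cap B(y,r)$ through $y$ is then a graph over its tangent plane that cuts the ball in two. We call it the *sheet* through $y$. Its curvature is $O(1/\operatorname{dist}(y,Y))$, and after scaling by $1/r$ it has uniform analytic bounds.

*Step 2: near $x$, at most one sheet matters.* Fix a small $\varepsilon>0$ and put $\rho=\rho(x)$. If $B(x,\varepsilon^3\rho)\subset\Omega$, we work on this ball. Otherwise let $y$ be a nearest boundary point to $x$. We claim that the part of $B(y,\varepsilon^2\rho)$ on the same side of the sheet through $y$ as $x$ lies in $\Omega$.

If not, this part contains a boundary point $y'$. In $B(y,\varepsilon\rho)$ the sheets through $y$ and $y'$ are disjoint, and each is within $O(\varepsilon^2\rho)$ of its tangent plane. So these planes make an angle $O(\varepsilon)$, and both sheets lie in one slab of width $O(\varepsilon^2\rho)$.

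The normal segment $(y,x]$ lies in $\Omega$, so $x$ is between the two sheets. Some coordinate direction has normal component at least $d^{-1/2}$. For this direction, $\ell_i(x)\le C\varepsilon^2\rho<\rho$, which is a contradiction.

*Step 3: scaling.* Rescale the ball or one-sided ball just found, of radius $r\asymp\rho$, to unit size, and multiply $u$ by $r^\gamma$.

* In (E), choose $\gamma>d/2-1$ with $(n-1)\gamma\le2$. This is possible by subcriticality.
* In (S), choose $\gamma=0$.
* In (NS), choose $\gamma=1$ and multiply $\pi$ by $r^2$.

A monomial of degree $j\le n$ in $P$ acquires the bounded factor $r^{2-(j-1)\gamma}$, and (NS) keeps its form. The rescaled data have uniform analytic bounds. The norms required in (T5) are uniformly bounded, by Sobolev embedding for $H^1_0(\Omega)$. Apply (T5) and scale back. ∎

For a box $T$, let $f_T$ be $v\circ\psi|_T$, transplanted affinely to $Q=[-1,1]^d$.

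**Proposition 9.** *The cells can be chosen, with the dependence stated in Theorem 1, so that every $f_T$ extends holomorphically to a fixed complex neighbourhood of $Q$, with bound $C|T|^{-M}$. On each box, $|\det D\psi|$ varies by at most a fixed factor.*

*Proof.* The last assertion holds for all cells from Proposition 7, because $|\det D\psi|=\prod_i(b_i-a_i)$ is tame and independent of $s_d$. If $d_*=d$, the first assertion follows from (3) with $E=\Omega$.

Let $d_*=d-1$. We partition $\Omega\setminus Y$ into finitely many definable sets $E$, each with a direction $e$, such that every segment in $E$ parallel to $e$ has length at most $C\rho$ at each of its points.

Where $\rho=\ell_i$, take the $i$-th coordinate direction. Elsewhere $\rho$ is the distance to one of the Lipschitz graphs $\{x_{d-1}=\theta_1(x''),\ x_d=\theta_2(x'')\}$, where $x''\in\mathbb R^{d-2}$. Then
$$\rho\asymp\max(|x_{d-1}-\theta_1|,|x_d-\theta_2|).$$
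Split according to which entry is smaller, and take the direction of the corresponding coordinate.

Apply Proposition 7 to each $E$, with $e$ as the last coordinate direction. On the resulting cells, $cW_{d-1}^M\le b_d-a_d\le C\rho$. Lemma 8 gives
$$|\partial_{s_d}^j(v\circ\psi)|\le C^{j+1}j!\,W_{d-1}^{-M}\qquad(0<s_d<1).$$
So interpolating $f_T$ in its last variable at the $j$ Chebyshev zeros has error at most $C|T|^{-M}e^{-bj}$.

These nodes are at distance at least $cj^{-2}$ from the endpoints. By (3), the restriction of $f_T$ to each node is holomorphic in a fixed neighbourhood of $[-1,1]^{d-1}$, with bound $C(j^2/|T|)^M$. Replace each restriction by its Chebyshev truncation of degree $j$. The Lebesgue constant of the interpolation is $O(\log j)$.

We obtain polynomials of degree at most $j$ in each variable that approximate $f_T$ uniformly within $C|T|^{-M}e^{-bj}$. Bernstein's inverse theorem gives the required extension. ∎

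## 6. Higher integrability

Meyers' argument needs the complement of $\Omega$ to be uniformly thick, and this can fail at cusps. We show that the failure is confined to codimension three, where Hardy's inequality is available.

**Proposition 10.** *If $\Gamma=\partial\Omega$, then $v\in L^q(\Omega)$ for some $q>2$. Moreover, for small $\tau>0$ there are Lipschitz cutoffs $0\le\chi_\tau\le1$, depending only on $\Omega$, such that*
$$\chi_\tau H^1(\mathbb R^d)|_\Omega\subset H^1_0(\Omega),\qquad|\nabla\chi_\tau|\le C\tau^{-M},\qquad\|u-\chi_\tau u\|_{H^1}\le C\tau^\sigma .$$

*Proof.* *Step 1: geometry.* Cover $\partial\Omega$ by Lipschitz graphs $\xi_j$ as before. Let $O_j$ be the interior of $\{y:(y,\xi_j(y))\in\partial\Omega\}$, and let $\Sigma$ be the union of the graphs over the sets $\overline{O_j}$.

The set $\partial\Omega\setminus\Sigma$ has dimension at most $d-2$. So it has zero capacity and does not locally separate $\mathbb R^d$. Adding it to $\Omega$ gives an open set with boundary $\Sigma$ and the same space $H^1_0$. We may thus assume $\partial\Omega=\Sigma$.

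Each $\partial O_j$ is an analytic hypersurface of $\mathbb R^{d-1}$ outside a closed definable set of dimension at most $d-3$. Cover the lifts of these exceptional sets by a finite union $Y'$ of definable Lipschitz graphs of dimension $d-3$. Put $\mu=\min(1,\operatorname{dist}(\cdot,Y'))$, with $\mu=1$ if $d=2$. Flattening each graph and using Hardy's inequality in $\mathbb R^3$ gives
$$\|\varphi/\mu\|_2\le C\|\nabla\varphi\|_2\qquad(\varphi\in H^1_0(\Omega)).\tag4$$

Fix a small $c_1>0$, depending on the Lipschitz constants. For $y\in\Sigma$, let $R(y)$ be the supremum of those $R\le1$ such that, for every $r\le R$, the set $\Sigma\cap B(y,r/2)$ contains the graph of some $\xi_j$ over a ball of radius $c_1r$.

Near each of its nonexceptional points, $\overline{O_j}$ is either a full neighbourhood or one side of a smooth hypersurface. So $R$ is locally bounded below on $\Sigma\setminus Y'$. Since $R$ is definable, compactness and (T1) give $R\ge c\mu^M$. We may take $M\ge1$.

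Extend functions in $H^1_0(\Omega)$ by zero. Their traces vanish on these pieces of graphs. The Sobolev–Poincaré inequality therefore gives
$$\|\varphi\|_{L^2(B(y,r))}\le C\|\nabla\varphi\|_{L^{2d/(d+2)}(B(y,r))}\qquad(y\in\Sigma,\ r\le c\mu(y)^M).\tag5$$

*Step 2: decay near $Y'$.* The equation can be written as $\operatorname{div}(A\nabla u)=\operatorname{div}F_1$, where $u,F_1\in L^{q_0}$ for some $q_0>2$. In (E) this follows from subcriticality, and in (S) from boundedness. In (NS) we take $A=\nu I$. There $u\otimes u\in L^3$, and $\pi\in L^{q_0}$ because the Stokes problem on a Lipschitz domain is well posed in $W_0^{1,q}\times L^q/\mathbb R$ for $q$ near $2$ [19].

Test with $\omega^2u$, where $\omega=(\mu+\epsilon)^{-\sigma}$. Since $|\nabla\omega|\le\sigma\omega/\mu$, Gårding's inequality and (4) give
$$(c-C\sigma)\|\nabla(\omega u)\|_2^2\le C\|\omega u\|_2^2+C\|\omega F_1\|_2^2 .$$
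Since $1/\mu\in L^1(\Omega)$, for small $\sigma$ the right-hand side stays bounded as $\epsilon\to0$. Hence
$$\mu^{-\sigma}\big(|\nabla u|+|u|/\mu\big)\in L^2(\Omega).\tag6$$

*Step 3: Meyers' argument away from $Y'$.* Consider balls $B(x,r)$ with $r\le c\mu(x)^M$. Combine Caccioppoli's inequality with the usual Sobolev–Poincaré inequality if $B(x,2r)\subset\Omega$, and with (5) if $B(x,2r)$ meets $\Sigma$. This gives a reverse Hölder inequality for $|\nabla u|$, with exponents $2$ and $2d/(d+2)$, inhomogeneous term $F_1$, and a uniform constant.

Apply Gehring's lemma [13, Ch. V] on a cover of $\Omega\cap\{\mu>\tau\}$ by balls of radius $c\tau^M$. It yields an exponent $q_1>2$, independent of $\tau$, with
$$\|\nabla u\|_{L^{q_1}(\mu>\tau)}\le C\tau^{-M'}.$$
On the set $\{\tau<\mu\le2\tau\}$, (6) bounds the $L^2$ norm of $\nabla u$ by $C\tau^\sigma$. By interpolation, the $L^q$ norm there is at most a constant times a positive power of $\tau$, provided $q>2$ is close enough to $2$. Summing over dyadic $\tau$ gives $\nabla u\in L^q$.

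*Step 4: cutoffs.* Let $\vartheta$ be a Lipschitz function with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$\chi_\tau=\vartheta(\mu/\tau)\,\vartheta(\operatorname{dist}(\cdot,\Sigma)/t),\qquad t=c'\tau^M,$$
with $c'$ small. The first two properties are clear.

The set $\Omega\cap\{\chi_\tau\ne1\}$ has measure $O(\tau)$. So Hölder's inequality handles $(1-\chi_\tau)u$ and $(1-\chi_\tau)\nabla u$. In $u\nabla\chi_\tau$, the derivative of the first factor is handled by (6).

For the second factor, cover the relevant set, with bounded overlap, by balls $B(y,3t)$ with $y\in\Sigma$ and $\mu(y)\ge\tau/2$. By (5) and Hölder's inequality, its contribution is at most $C\|\nabla u\|_{L^2(\operatorname{dist}(\cdot,\Sigma)<3t)}\le C\tau^\sigma$. ∎

## 7. Proofs of the main theorems

Choose the cells as in Proposition 9. Suppose that every $v$ lies in $L^{\bar q}(\Omega)$, and let $1\le q<\bar q$. We can always take $\bar q=2$. For Dirichlet conditions, Proposition 10 allows $\bar q>2$. We shall use that $|\psi(T)|\le C|T|$, and that $\sum_T|T|^\sigma<\infty$ for every $\sigma>0$.

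**Proof of Theorem 1.** Since the Jacobian is comparable to a constant on each box,
$$\|f_T\|_{L^1(Q)}\le C|\psi(T)|^{-1/\bar q}.$$
So the tensor Legendre coefficient of $f_T$ with index $\beta$ is at most $C(1+|\beta|)^d|\psi(T)|^{-1/\bar q}$. By Proposition 9 it is also at most $Ce^{-b|\beta|}|T|^{-M}$.

Take the geometric mean of these bounds, with weights $1-\epsilon$ and $\epsilon$. The coefficients still decay exponentially. Hence, on a smaller complex neighbourhood of $Q$ that depends on $\epsilon$ but not on $T$,
$$|f_T|\le C|\psi(T)|^{-1/\bar q}\,|T|^{-M\epsilon}.$$
For $i\le d_*$, the weight $w_i$ is comparable to the $i$-th side of $T$. Cauchy's estimates therefore give
$$\|\mathcal D^\alpha v\|_{L^q(\psi(T))}\le C^{|\alpha|+1}\alpha!\,|T|^{1/q-1/\bar q-M\epsilon}.$$
Choose $\epsilon$ so that the last exponent is positive, and sum over $T$. ∎

**Proof of Theorem 2.** (a) The entries of $(D\psi)^{-1}$ are polynomials in $s_d$ whose coefficients are continuous definable functions of the other variables. By (T1), they are $O(|T|^{-M})$ on $T$. By Proposition 9, Chebyshev truncation of degree $L$ therefore approximates $u$ and its gradient on $\psi(T)$, with uniform error at most $C|T|^{-M}e^{-bL}$.

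Use this approximation when $|T|\ge2^{-\epsilon L}$, and put $u_L=0$ on the other elements. For small fixed $\epsilon<1$ we have $u_L\in S_L$, and the error on the retained elements is $O(e^{-b'L})$.

The other elements have total measure at most $C2^{-\epsilon L/2}\sum_T|T|^{1/2}$. Since $q<\bar q$, Hölder's inequality makes their contribution exponentially small. The pressure is treated in the same way. Finally, $L\asymp N^{1/(d+d_*)}$.

(b) Extend $u$ and the functions in $S_L$ by zero. Let $|y|\le t\le1$. Use (2) on $\{\delta>2t\}$ and Hölder's inequality on $\{\delta\le2t\}$, whose relevant bounded part has measure $O(t)$ by (T3). This gives
$$\|\nabla u(\cdot+y)-\nabla u\|_{L^2(\mathbb R^d)}\le C|y|\,t^{-d/2-1}+Ct^{1/2-1/q}.$$
Choose $t$ to be a small power of $|y|$. For a standard mollifier $J_h$ we obtain $\|u-J_h*u\|_{H^1(\mathbb R^d)}\le Ch^\sigma$, where we may take $\sigma\le1$.

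Define
$$V_L=\{\chi_\tau\,(J_h*g):g\in S_L\}\subset H^1_0(\Omega).$$
By Proposition 10 and part (a),
$$\|u-\chi_\tau(J_h*u_L)\|_{H^1}\le C\tau^\sigma+C\tau^{-M}\big(h^\sigma+h^{-1}e^{-bL}\big).$$
With $h=e^{-bL/2}$ and $\tau=h^{\sigma/(2M)}$, the right-hand side is exponentially small in $L$. ∎
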